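\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{obs}[lemma]{Remark}
\newtheorem*{example}{Example}

\newcommand{\id}{\mathrm{id}}
\newcommand{\Is}{\mathrm{Isom}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\bG}{\mathbf{G}}

\title[Amenable groups in bounded nonpositive curvature]{Hadamard manifolds of bounded curvature: classification of the discrete amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

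\begin{abstract}
We prove that an amenable group acts discretely on some Hadamard manifold with $-1\le K\le 0$ if and only if it is virtually an extension of a subgroup of $\Q^r$ by a finitely generated torsion-free nilpotent group. In particular the finitely generated ones are exactly the virtually polycyclic groups. The group $\Q$ is the fundamental group of a complete $4$-manifold with $-1\le K<0$, whereas the rational Heisenberg group does not occur in any dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A \emph{Hadamard manifold} is a complete, simply connected Riemannian manifold with sectional curvature $K\le 0$. It has \emph{bounded curvature} if $K$ is also bounded below, so that $-1\le K\le 0$ after rescaling. We determine the amenable groups that act discretely on these manifolds.

\begin{theorem}
\label{theo-classification}
For an amenable group $\Gamma$ the following are equivalent.
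\begin{itemize}
\item[(i)] $\Gamma$ is isomorphic to a discrete group of isometries of a Hadamard manifold with $-1\le K\le 0$.
\item[(ii)] Some finite index subgroup $\Gamma_1<\Gamma$ fits in an exact sequence
$$1\to N\to \Gamma_1\to A\to 1,$$
where $N$ is finitely generated, torsion-free and nilpotent, and $A$ is a subgroup of $\Q^r$ for some $r$.
\end{itemize}
\end{theorem}

Parabolic isometries are allowed in (i), and nothing is assumed about the quotient. For torsion-free groups the theorem therefore lists the amenable subgroups of the fundamental groups of all complete manifolds with $-1\le K\le 0$.

This is the amenable case of the problem of describing the fundamental groups of open manifolds of bounded nonpositive curvature, for which we refer to the survey \cite{Bel13}. The answer was known under additional hypotheses. For closed manifolds, solvable subgroups are finitely generated and virtually abelian by Gromoll--Wolf \cite{GW71} and Lawson--Yau \cite{LY72}. For symmetric spaces, discrete amenable groups are virtually polycyclic by the theorems of Mostow \cite{Mos57} and Tits \cite{Tit72}. In pinched negative curvature they are virtually nilpotent, and Bowditch \cite{Bow93} proved that they are finitely generated. Ji and Wu \cite{JW18} showed that the cusp groups of finite volume visibility manifolds of bounded curvature are virtually nilpotent.

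In general an amenable group preserves a flat or fixes a point at infinity \cite{BS87,AB98}. Starting from this, Caprace and Monod \cite{CM13} proved that a discrete amenable group of isometries of a proper \emph{cocompact} CAT$(0)$-space is virtually solvable of finite rank, modulo a locally finite normal subgroup. Without cocompactness, Hou, Izeki, Ji, Karlsson and Wu \cite{HIJKW26} recently showed that a finitely generated amenable group acting without a fixed point on a complete finite dimensional CAT$(0)$-space has positive virtual first Betti number.

The methods of these papers, together with the Margulis Lemma, show without much effort that the groups in (i) are virtually solvable of finite rank (Section \ref{subsec-solvable}). The real problem is to decide where infinite generation can occur. The next result excludes it in two situations, and gives the implication (i)$\Rightarrow$(ii).

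\begin{theorem}
\label{theo-finiteness}
Let $X$ be a Hadamard manifold with $-1\le K\le 0$, let $\Gamma<\Is(X)$ be discrete and amenable, and let $M\triangleleft\Gamma$ be torsion-free abelian of finite rank. Then $M$ is finitely generated in each of the following cases.
\begin{itemize}
\item[(a)] Some $t\in\Gamma$ acts on $M\otimes\Q$ with no root of unity among its eigenvalues.
\item[(b)] $M$ is central and each of its elements has a positive power in $[\Gamma,\Gamma]$.
\end{itemize}
\end{theorem}

Like the proof of Bowditch's theorem, the proof studies the rotational parts of isometries. We follow them along a path on which all displacements stay bounded. If the curvature tends to $0$ along the path, the rotational parts need not converge: they can drift slowly, by an unbounded total amount. In case (a) the drift is prevented by conjugation with $t$. In case (b) it is prevented by the bound on the flux of the curvature through a surface spanning a product of commutators.

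The drift does happen in other cases, and it produces infinitely generated groups. This gives the implication (ii)$\Rightarrow$(i).

\begin{theorem}
\label{theo-rationals}
Every subgroup of $\Q$ is the fundamental group of a complete Riemannian $4$-manifold with $-1\le K<0$.
\end{theorem}

The dimension is optimal and the universal cover is a visibility manifold (Remark \ref{rmk-sharp}). The curvature cannot be pinched unless the group is cyclic, by \cite{Bow93}. The construction adds one root at a time by a screw motion and then untwists it far away. This scheme is close to the one used by Bru\`e, Naber and Semola \cite{BNS25} for nonnegative Ricci curvature, and to the method of Anosov and Katok \cite{AK70}. What matters here is that the untwisting can be done with the sectional curvature negative and bounded.

One may ask whether Theorem \ref{theo-classification} extends to singular spaces of bounded geometry. It does not.

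\begin{example}
The group $\SL_3(\Z[\frac12])$ acts properly on the product of a symmetric space and a locally finite Euclidean building. It contains the Baumslag--Solitar group $\Z[\frac12]\rtimes_2\Z$ and the group
$$H=\left\{\begin{pmatrix}1&a&c\\0&1&b\\0&0&1\end{pmatrix}:\ a,b\in\Z,\ c\in\Z[\tfrac12]\right\}.$$
Neither satisfies (ii), because $N$ would have to contain a finite index subgroup of $\Z[\frac12]$. So no group containing one of them acts discretely on a Hadamard manifold of bounded curvature. This applies to the rational Heisenberg group. In contrast, the product of the integral Heisenberg group with $\Q$ does act.
\end{example}

For finitely generated groups we obtain a solvable subgroup theorem that needs no compactness.

\begin{theorem}
\label{theo-polycyclic}
A finitely generated amenable group is isomorphic to a discrete group of isometries of a Hadamard manifold with $-1\le K\le 0$ if and only if it is virtually polycyclic.
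\end{theorem}

\section{Notation and background}

In this section and in the next one, $X$ is an $n$-dimensional Hadamard manifold with $-1\le K\le 0$. A discrete subgroup of $\Is(X)$ is countable and acts properly. Amenability always refers to the abstract group.

\subsection{Displacements and rotational parts}

Let $g\in\Is(X)$ and $x\in X$. We write $P_\alpha$ for the parallel transport along a curve $\alpha$, and $P_{x\to y}$ when $\alpha$ is the geodesic from $x$ to $y$. We set
$$\delta_x(g)=d(x,gx),\qquad R_x(g)=P_{gx\to x}\circ d_xg\in O(T_xX),$$
$$|g|_x=\delta_x(g)+\|R_x(g)-\id\|,$$
where $\|\cdot\|$ is the operator norm. The function $x\mapsto\delta_x(g)$ is convex. Estimates like the following are familiar from the theory of almost flat manifolds \cite{BK81}.

\begin{lemma}
\label{lemma-rotation}
There are constants $c,\eta_0>0$, depending only on $n$, such that the following holds for all $g,h\in\Is(X)$ and $x\in X$.
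\begin{itemize}
\item[(i)] $R_x(g^{-1})=R_x(g)^{-1}$ and $\|R_x(gh)-R_x(g)R_x(h)\|\le c\,\delta_x(g)\delta_x(h)$.
\item[(ii)] Let $\alpha$ be a loop at $x$ of length $L$ whose points are moved at most $\varepsilon$ by $g$. Then $\|R_x(g)P_\alpha-P_\alpha R_x(g)\|\le cL\varepsilon$.
\item[(iii)] If $|g|_x\le\eta_0$, then $|g^2|_x\ge\frac32|g|_x$ and $|hg|_x\le 2|h|_x+|g|_x$.
\end{itemize}
\end{lemma}

\begin{proof}
The curvature tensor is bounded. So there is $c=c(n)$ such that $\|P_\alpha-\id\|\le c\cdot a$ whenever the loop $\alpha$ bounds a disc of area $a$ \cite[\S 6.2]{BK81}. Consider two curves of lengths $L_0,L_1$ which are pointwise $\varepsilon$-close. The norm of a Jacobi field is convex, so the geodesic homotopy between them has area at most $\varepsilon(L_0+L_1)/2$. In particular a geodesic triangle with two sides of lengths $b\le a$ bounds a disc of area at most $ab$, namely the cone over the side of length $b$.

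The first claim of (i) is clear. The maps $R_x(gh)$ and $R_x(g)R_x(h)$ differ by the parallel transport around the triangle with vertices $x,gx,ghx$, and this gives the second claim. The map $R_x(g)P_\alpha R_x(g)^{-1}$ is the transport along $g\alpha$, joined to $x$ by the geodesic $[x,gx]$. So (ii) follows from the geodesic homotopy between $\alpha$ and $g\alpha$.

For (iii) take $\eta_0=1/(2+2c)$. Write $R=R_x(g)$ and $gx=\exp_x v$. The map $\exp_{gx}^{-1}$ is $1$-Lipschitz. It sends $g^2x$ to $d_xg(v)$ and $x$ to $-P_{x\to gx}v$. Hence
$$\delta_x(g^2)\ge|Rv+v|\ge(2-\eta_0)\delta_x(g).$$
Moreover $\|R^2-\id\|=\|(R+\id)(R-\id)\|\ge(2-\eta_0)\|R-\id\|$. By (i) we get $|g^2|_x\ge(2-\eta_0-c\eta_0)|g|_x=\frac32|g|_x$. Again by (i), $|hg|_x\le|h|_x+|g|_x+c\eta_0|h|_x$, and $c\eta_0\le1$.
\end{proof}

\subsection{Limit actions of amenable groups}

By the theorem of Adams and Ballmann \cite{AB98}, an amenable group of isometries of a proper CAT$(0)$-space preserves a flat, possibly a point, or fixes a point at infinity. The second alternative can be removed by passing repeatedly to a limit. This idea is used in \cite{Cap09,CM13}, and with ultralimits in \cite[\S 2.1]{HIJKW26}. We need the following version.

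\begin{prop}
\label{prop-path}
Let $\Gamma<\Is(X)$ be countable and amenable. Then there are a homomorphism $\varphi\colon\Gamma\to\Is(\R^k)$ with $k\le n$ and a continuous path $(x_s)_{s\ge0}$ in $X$ such that $\varphi(\Gamma)$ preserves no proper affine subspace and
$$\limsup_{s\to\infty}\delta_{x_s}(g)\le|\varphi(g)0|\qquad\text{for every }g\in\Gamma.$$
\end{prop}

\begin{proof}
Let $\mathcal D$ be the closure of $\{\delta_x:x\in X\}$ in $\R^\Gamma$. By volume comparison there is $C$ such that $Y=X$ satisfies the following two conditions.
\begin{itemize}
\item[--] For every $\varepsilon\in(0,1)$, a subset of $Y$ whose mutual distances lie in $(\varepsilon,1)$ has at most $C\varepsilon^{-n}$ points.
\item[--] For every $y\in Y$ the function $g\mapsto d(y,gy)$ belongs to $\mathcal D$.
\end{itemize}
Let $\mathcal Y$ be the class of complete CAT$(0)$-spaces $Y$ with an isometric $\Gamma$-action that satisfy both. These spaces are proper and their flats have dimension at most $n$. The class $\mathcal Y$ is stable under passing to closed, convex, invariant subsets. It is also stable under ultralimits $\lim_\omega(Y,y_j)$, provided $d(y_j,gy_j)$ is bounded for each $g$.

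Choose $\R^l\times Z\in\mathcal Y$, with a diagonal action, such that $l$ is maximal. Suppose that $\Gamma$ fixes the endpoint of a ray $\sigma$ in $Z$. Displacements are bounded along $\sigma$, so $\R^l\times Z_\omega\in\mathcal Y$, where $Z_\omega=\lim_\omega(Z,\sigma(j))$. The line $u\mapsto\lim_\omega\sigma(j+u)$ is parallel to all its $\Gamma$-translates. The union of its parallels is thus a closed, convex, invariant subset $\R\times Z'$ of $Z_\omega$, on which the action is diagonal \cite[II.2.14 and I.5.3]{BH99}. This contradicts the maximality of $l$.

Therefore $\Gamma$ preserves a flat in $Z$, and $\mathcal Y$ contains a Euclidean space. Let $\R^k$ be one of least dimension and let $\varphi$ be the action on it. Choose points $x_j\in X$, $j\in\mathbb N$, with $\delta_{x_j}(g)\to|\varphi(g)0|$ for every $g$, and join consecutive points by geodesics. The convexity of the displacement functions gives the inequality.
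\end{proof}

\subsection{Solvable groups of finite rank}
\label{subsec-solvable}

We use the following classical facts.
\begin{itemize}
\item[(F1)] A solvable subgroup of $\GL_n(\CC)$ has a triangularizable normal subgroup of index bounded in terms of $n$ (Mal'cev, see \cite[\S 3.1]{LR04}). A triangularizable group of unitary matrices is abelian. So there is $m=m(n)\ge1$ such that $a^m$ and $b^m$ commute whenever $a,b\in O(n)$ generate a solvable group.
\item[(F2)] A solvable group of finite Hirsch length whose locally finite subgroups are finite is virtually torsion-free \cite[\S 5.2]{LR04}. A torsion-free solvable group of finite Hirsch length is linear over $\Q$ \cite{Weh74}.
\item[(F3)] The Hirsch length of a solvable group equals its rational homological dimension \cite{Sta70}. In particular it is at most $n$ if the group acts properly on $X$.
\item[(F4)] Let $\mathbf U$ be a unipotent $\Q$-group and let $H<\mathbf U(\Q)$ be Zariski dense. Then every element of $\mathbf U(\Q)$ has a positive power in $H$ \cite[Chapter II]{Rag72}.
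\end{itemize}
Recall also that periodic subgroups of $\GL_d(\Q)$ are finite.

\begin{prop}
\label{prop-solvable}
A discrete amenable group $\Gamma<\Is(X)$ is virtually solvable of finite Hirsch length, and its locally finite subgroups are finite.
\end{prop}

\begin{proof}
A locally finite subgroup is an increasing union of finite groups. Their fixed sets form a decreasing sequence of nonempty, connected, complete, totally geodesic submanifolds, which must stabilize. So the subgroup fixes a point, and it is finite.

Take $\varphi$ and $(x_s)$ from Proposition \ref{prop-path}. The elements of a finite subset of $\ker\varphi$ move $x_s$ arbitrarily little when $s$ is large. By the Margulis Lemma \cite[\S\S 8--9]{BGS85}, each finitely generated subgroup of $\ker\varphi$ has a nilpotent subgroup of index at most $I(n)$. It has only finitely many such subgroups, so K\"onig's lemma gives a locally nilpotent subgroup $\Gamma_0$ of finite index in $\ker\varphi$.

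The torsion subgroup of $\Gamma_0$ is locally finite, hence finite. The quotient is torsion-free and, by (F3), its finitely generated subgroups are nilpotent of class at most $n$. So $\Gamma_0$ is solvable. The group $\varphi(\Gamma)$ is amenable and linear in characteristic zero, so it is virtually solvable \cite{Tit72}. Hence $\Gamma$ is virtually solvable, and (F3) bounds its Hirsch length.
\end{proof}

\begin{lemma}
\label{lemma-linear}
Let $\Gamma$ be a virtually solvable group of finite Hirsch length whose locally finite subgroups are finite. Then $\Gamma$ has a finite index subgroup $\Gamma_1$ that embeds in some $\GL_d(\Q)$ with connected solvable Zariski closure $\bG$, in such a way that $N=\Gamma_1\cap[\bG,\bG]$ has the following properties:
\begin{itemize}
\item[--] $N$ is unipotent, and in particular torsion-free and nilpotent;
\item[--] every element of $N$ has a positive power in $[\Gamma_1,\Gamma_1]$;
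\item[--] $\Gamma_1/N$ embeds in $\Q^r$ for some $r$.
\end{itemize}
\end{lemma}

\begin{proof}
By (F2) some solvable finite index subgroup $\Gamma_1$ is linear over $\Q$, and we can assume that its Zariski closure $\bG$ is connected. Then $[\bG,\bG]$ is unipotent. The abelian group $\Gamma_1/N$ has finite rank. It embeds in $(\bG/[\bG,\bG])(\Q)$, so its torsion subgroup is finite, and it has a torsion-free subgroup of finite index. We replace $\Gamma_1$ by the preimage of this subgroup, which changes neither $\bG$ nor $N$. Finally $[\Gamma_1,\Gamma_1]$ is Zariski dense in $[\bG,\bG]$, and (F4) applies.
\end{proof}

\section{The proof of Theorem \ref{theo-finiteness}}

We regard a torsion-free abelian group $M$ of finite rank as a subgroup of the vector space $V=M\otimes\R$. A subgroup of $M$ is finitely generated if and only if it is discrete in $V$. Both cases of the theorem will follow from one criterion.

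\begin{prop}
\label{prop-criterion}
Let $M<\Is(X)$ be discrete, torsion-free and abelian of finite rank. Let $\psi_1,\dots,\psi_q\colon M\to S^1$ be characters, where $q\ge0$, and define
$$\iota\colon M\to V\times(S^1)^q,\qquad \iota(g)=(g,\psi_1(g),\dots,\psi_q(g)).$$
Let $(x_s)_{s\ge0}$ be a continuous path in $X$ and set $\nu(g)=\limsup_{s\to\infty}|g|_{x_s}$. If $\nu(g)$ tends to $0$ as $\iota(g)$ tends to the identity, then $M$ is finitely generated.
\end{prop}

\begin{proof}
Suppose it is not. Discrete subgroups of $V\times(S^1)^q$ are finitely generated, so the closure $L$ of $\iota(M)$ is a Lie group of positive dimension. Fix an invariant flat metric on $V\times(S^1)^q$. Let $B_\rho$ be the set of $g\in M$ such that $\iota(g)$ is at distance less than $\rho$ from the identity. Each $B_\rho$ is infinite. Put $\eta=\eta_0/5$ and choose $\rho$ so that $\nu<\eta$ on $B_{2\rho}$.

The set $\iota(B_{2\rho})$ is relatively compact, so it is covered by finitely many open $\rho$-balls with centres in it. Thus there is a finite set $P\subset B_{2\rho}$ such that every $g\in B_\rho$ satisfies
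\begin{equation}
\label{eq-square}
g^2=pg'\qquad\text{for some }p\in P\text{ and }g'\in B_\rho.
\end{equation}
Choose $s_0$ such that $|p|_{x_s}<\eta$ for all $p\in P$ and $s\ge s_0$.

Fix $g_0\in B_\rho$. The group $\langle P,g_0\rangle$ is discrete in $V$, so $F=\langle P,g_0\rangle\cap B_\rho$ is finite. If $g\in F$, then the element $g'$ of \eqref{eq-square} is in $F$ too. The function
$$f(s)=\max_{g\in F}|g|_{x_s}$$
is continuous, and $f(s)<\eta$ for large $s$. Suppose that $s\ge s_0$ and $f(s)\le\eta_0$. Apply \eqref{eq-square} and Lemma \ref{lemma-rotation}(iii) to an element realizing the maximum. This gives $\frac32f(s)\le2\eta+f(s)$, that is $f(s)\le4\eta$. So $f$ omits the interval $(4\eta,5\eta]$ on $[s_0,\infty)$, and by continuity $f(s_0)\le4\eta$.

The number $s_0$ does not depend on $g_0$. Hence all the elements of the infinite set $B_\rho$ move $x_{s_0}$ by at most $4\eta$, which contradicts discreteness.
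\end{proof}

For the rest of the section $\Gamma$ and $M$ are as in Theorem \ref{theo-finiteness}, and $\varphi$ and $(x_s)$ are given by Proposition \ref{prop-path}. A continuous orthonormal frame along the path allows us to view $R_{x_s}(g)$ as a matrix in $O(n)$.

\begin{proof}[Proof of Theorem \ref{theo-finiteness}(a)]
Let $T\in\GL(V)$ be the conjugation by $t$ and let $m$ be as in (F1). For $g\in M$ put $g^*=t^mg^mt^{-m}g^{-m}$. The map $g\mapsto g^*$ is the restriction of the invertible linear map $m(T^m-\id)$. So the groups $M^*=\{g^*:g\in M\}$ and $M^{**}=\{g^*:g\in M^*\}$ are $T$-invariant and isomorphic to $M$.

By (F1) the linear part of $\varphi(g^*)$ is trivial. Thus $M^*$ acts on $\R^k$ by translations, and the translation vector extends to a linear map on $V$. For a fixed norm on $V$ we obtain a constant $C$ with
\begin{equation}
\label{eq-linear}
\limsup_{s\to\infty}\delta_{x_s}(g)\le C\|g\|\qquad\text{for every }g\in M^*.
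\end{equation}

By Proposition \ref{prop-criterion}, applied to $M^{**}$ with $q=0$, it suffices to show that $\nu(g^*)\to0$ as $g\in M^*$ tends to $0$ in $V$. If this fails, there are $\varepsilon>0$ and $g_j\in M^*$ with $g_j\to0$ and $\nu(g_j^*)>\varepsilon$. By \eqref{eq-linear} we can choose points $y_j=x_{s_j}$ such that
$$|g_j^*|_{y_j}>\varepsilon\qquad\text{and}\qquad\delta_{y_j}(T^ig_j)\le C\|T^ig_j\|+1/j\quad\text{for }|i|\le j.$$
Hence $\delta_{y_j}(T^ig_j)\to0$ for each $i\in\Z$, while $\delta_{y_j}(t)$ is bounded.

Passing to a subsequence, $R_{y_j}(g_j)\to a$ and $R_{y_j}(t)\to b$ in $O(n)$. Lemma \ref{lemma-rotation}(i), applied to both sides of $t\cdot T^ig_j=T^{i+1}g_j\cdot t$, shows that $R_{y_j}(T^ig_j)\to b^iab^{-i}$ for every $i\in\Z$. By the same lemma these limits commute with each other. So $\langle a,b\rangle$ is solvable.

Since $g_j^*=(T^mg_j)^mg_j^{-m}$, we conclude that $\delta_{y_j}(g_j^*)\to0$ and that $R_{y_j}(g_j^*)$ tends to $b^ma^mb^{-m}a^{-m}$. This matrix is the identity by (F1), which contradicts $|g_j^*|_{y_j}>\varepsilon$.
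\end{proof}

In case (b) the rotational parts of $M$ accumulate on a connected family of unitary representations of $M$. We show that their weights stay at bounded distance from finitely many fixed characters, which will be the $\psi_i$ of the criterion.

\begin{proof}[Proof of Theorem \ref{theo-finiteness}(b)]
Suppose that $M$ is not finitely generated. The identity component $V_0$ of its closure in $V$ is a nonzero subspace, and $M\cap V_0$ is dense in $V_0$. We replace $M$ by $M\cap V_0$, so that $M$ is dense in $V\ne0$.

Choose a basis $z_1,\dots,z_r$ of $V$ contained in $M\cap[\Gamma,\Gamma]$, and put $\Lambda=\langle z_1,\dots,z_r\rangle$. On $V^*$ we use the norm $|\tau|=\max_i|\tau(z_i)|$. Let $\widehat M$ be the compact metrizable group of characters of $M$. The continuous homomorphism
$$e\colon V^*\to\widehat M,\qquad e(\tau)(g)=\exp(\sqrt{-1}\,\tau(g)),$$
is injective because $M$ is dense. We set $\dist(\chi,\chi')=|\tau|$ if $\chi'=\chi\, e(\tau)$, and $\dist(\chi,\chi')=\infty$ if there is no such $\tau$. This function satisfies the triangle inequality. It is lower semicontinuous, since $e$ sends closed balls to compact sets.

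\medskip
\noindent\textbf{Step 1:} \emph{$\delta_{x_s}(g)\to0$ for every $g\in M$.}

Since $g$ is central, the set where $\varphi(g)$ has minimal displacement is an invariant affine subspace, hence all of $\R^k$. So $\varphi(g)$ is a translation. Its vector lies in the subspace fixed by the linear parts of $\varphi(\Gamma)$. Let $\pi$ be the orthogonal projection onto this subspace. Then $\gamma\mapsto\pi(\varphi(\gamma)0)$ is a homomorphism from $\Gamma$ to a vector space, so it vanishes on $M$. Therefore $\varphi(g)=\id$, and the claim follows from Proposition \ref{prop-path}.

\medskip
\noindent\textbf{Step 2:} \emph{the space $\Omega$ of limits.}

For each $i$ write $z_i=\gamma_1\cdots\gamma_l$, where the word on the right is a product of commutators. Let $\sigma\colon[0,1]\to X$ be the broken geodesic through $x_s,\gamma_1x_s,\gamma_1\gamma_2x_s,\dots,z_ix_s$, with each segment covered at constant speed in time $1/l$. Let $U_{i,s}(u)\in O(n)$ be the transport along $\sigma|_{[0,u]}$ followed by the geodesic back to $x_s$. From the definitions,
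\begin{equation}
\label{eq-holonomy}
U_{i,s}(0)=\id,\qquad R_{x_s}(z_i)=U_{i,s}(1)\,R_{x_s}(\gamma_1)\cdots R_{x_s}(\gamma_l).
\end{equation}
The speed of $\sigma$ is bounded independently of $s$. So the estimate for triangles in the proof of Lemma \ref{lemma-rotation} shows that the paths $U_{i,s}$ are uniformly Lipschitz. Therefore
$$s\longmapsto\big((R_{x_s}(\gamma))_{\gamma\in\Gamma},\,U_{1,s},\dots,U_{r,s}\big)\in O(n)^\Gamma\times C^0([0,1],O(n))^r$$
is a continuous path with relatively compact image. The set $\Omega$ of its accumulation points as $s\to\infty$ is nonempty, compact, metrizable and connected.

Let $\omega=(R,U_1,\dots,U_r)\in\Omega$. By Step 1 and Lemma \ref{lemma-rotation}(i), the restriction of $R$ to $M$ is a representation that commutes with every $R(\gamma)$. For $g\in M$ the convex set $\{y:\delta_y(g)\le\delta_{x_s}(g)\}$ contains the orbit $\Gamma x_s$, hence also the loops defining $U_{i,s}$. By Lemma \ref{lemma-rotation}(ii), $R(M)$ commutes with every $U_i(u)$ as well.

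Thus $\CC^n$ is the sum of the weight spaces of $R|_M$, and each of them is preserved by all the $R(\gamma)$ and $U_i(u)$. We call the corresponding characters the \emph{weights} of $\omega$.

Let $S$ be a set of weights of $\omega$ and let $E_S$ be the sum of their weight spaces. Define $c_S\in V^*$ by letting $c_S(z_i)$ be the total increment of the argument along the path $u\mapsto\det(U_i(u)|_{E_S})$. The uniform Lipschitz bound gives a constant $C_0$ such that $|c_S|\le C_0$ for all $\omega$ and $S$. The matrix $R(\gamma_1)\cdots R(\gamma_l)$ is a product of commutators of matrices preserving $E_S$, so its determinant on $E_S$ is $1$. By \eqref{eq-holonomy},
\begin{equation}
\label{eq-determinant}
\det(R(z)|_{E_S})=e(c_S)(z)\qquad\text{for every }z\in\Lambda.
\end{equation}

\medskip
\noindent\textbf{Step 3:} \emph{clusters of weights and their centres.}

For $D>0$, the \emph{$D$-clusters} of $\omega$ are the classes of the equivalence relation on its weights generated by $\dist\le D$. The maximum over $\Omega$ of the number of $D$-clusters is a nonincreasing function of $D$ with values in $\{1,\dots,n\}$. So it is equal to a constant $q$ for all $D\ge D_0$. Let $\Omega_0$ be the set of $\omega$ with exactly $q$ distinct $D_0$-clusters.

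Let $S$ be a $D_0$-cluster of $\omega\in\Omega_0$. List its weights with multiplicity as $\chi_1,\dots,\chi_d$, and write $\chi_a=\chi_1e(\tau_a)$, so that $|\tau_a|\le nD_0$. The \emph{centre} of $S$ is the character
$$\psi_S=\chi_1\,e\Big(\frac{\tau_1+\dots+\tau_d-c_S}{d}\Big).$$
It does not depend on the ordering of the weights. With $C_1=2nD_0+C_0$ we have
\begin{equation}
\label{eq-centre}
\dist(\chi,\psi_S)\le C_1\qquad\text{for every }\chi\in S.
\end{equation}
Moreover $\psi_S^d=\chi_1\cdots\chi_d\,e(-c_S)$ is trivial on $\Lambda$, by \eqref{eq-determinant}. So $\psi_S$ belongs to the group $\mathcal T$ of characters that are trivial on $n!\Lambda$. This group is dual to the torsion group $M/n!\Lambda$, so it is compact and totally disconnected.

The centres define a map $\Psi$ from $\Omega_0$ to the space $\mathcal T_q$ of unordered $q$-tuples of elements of $\mathcal T$. The space $\mathcal T_q$ is compact and has a basis of clopen sets.

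\medskip
\noindent\textbf{Step 4:} \emph{$\Omega_0$ is open in $\Omega$ and $\Psi$ is continuous.}

Let $\omega_j\to\omega\in\Omega_0$. For each $j$ choose an orthonormal basis of $\CC^n$ made of weight vectors of $\omega_j$. Along a subsequence the bases and their weights converge. The limit is a basis of weight vectors of $\omega$, with its weights. The $D_0$-clusters of $\omega$ divide the index set $\{1,\dots,n\}$ into $q$ blocks.

By lower semicontinuity, for large $j$ the weights of $\omega_j$ in different blocks are more than $D_0$ apart. Since $\omega_j$ has at most $q$ clusters, they are given exactly by the blocks. So $\omega_j\in\Omega_0$.

Fix a block. The corresponding forms $\tau_a$ for $\omega_j$ are bounded. They converge to those for $\omega$, because $e$ is continuous and injective. The forms $c_S$ converge as well, because the matrices of the paths $U_i$ in the chosen bases converge uniformly. Hence $\Psi(\omega_j)\to\Psi(\omega)$ along the subsequence. The argument applies to every subsequence of $(\omega_j)$, so the claim follows.

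\medskip
\noindent\textbf{Step 5:} \emph{$\Omega_0=\Omega$ and $\Psi$ is constant.}

Choose $\omega_0\in\Omega$ with $q$ distinct $(D_0+4C_1)$-clusters. These are also its $D_0$-clusters, by the maximality of $q$. By \eqref{eq-centre} their centres are pairwise more than $D_0+2C_1$ apart. This is an open condition on $\mathcal T_q$, so it holds throughout a clopen neighbourhood $\mathcal N$ of $\Psi(\omega_0)$. The set $\Psi^{-1}(\mathcal N)$ is nonempty, and it is open in $\Omega$ by Step 4.

To see that it is closed, let $\omega_j\in\Psi^{-1}(\mathcal N)$ converge to $\omega\in\Omega$. Extract converging bases of weight vectors as in Step 4. We can also assume that the partition of $\{1,\dots,n\}$ given by the clusters of $\omega_j$ is constant, and that the centres converge to a tuple in $\mathcal N$. By lower semicontinuity, the weights of $\omega$ in each block are within $C_1$ of the corresponding limit centre. So weights of $\omega$ in different blocks are more than $D_0$ apart. Thus $\omega\in\Omega_0$, and $\Psi(\omega)\in\mathcal N$ by continuity.

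Since $\Omega$ is connected, $\Psi^{-1}(\mathcal N)=\Omega$. Since $\mathcal T_q$ is totally disconnected, $\Psi$ is constant.

\medskip
\noindent\textbf{Step 6:} \emph{conclusion.}

Let $(\psi_1,\dots,\psi_q)$ be the value of $\Psi$. By \eqref{eq-centre}, every weight of every $\omega\in\Omega$ has the form $\psi_a\,e(\tau)$ with $|\tau|\le C_1$. Together with Step 1 this gives, for $g=\sum_i\lambda_iz_i\in M$,
$$\nu(g)=\max_{\omega\in\Omega}\|R(g)-\id\|\le\max_a|\psi_a(g)-1|+C_1\sum_i|\lambda_i|.$$
By Proposition \ref{prop-criterion} the group $M$ is finitely generated. This is impossible, because $M$ is dense in $V\neq0$.
\end{proof}

\section{The proof of Theorem \ref{theo-rationals}}

We use the model $\HH^3=\{(w,y)\in\CC\times(0,\infty)\}$ with the metric $g_H=(|dw|^2+dy^2)/y^2$. In this section $s$ and $u$ denote the functions
$$s=\log y,\qquad u=\log\sqrt{|w|^2+y^2},$$
so that $s\le u$. Let $r$ be the distance from the axis $\{w=0\}$ and let $\theta=\arg w$. Then
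$$g_H=dr^2+\sinh^2r\,d\theta^2+\cosh^2r\,du^2.$$

Fix a smooth function $h\colon\R\to(0,\infty)$ with $h'<0<h''$, equal to $e^{-s}$ near $-\infty$ and to $(\log s)^{-1/2}$ near $+\infty$. The ratios $h'/h$ and $h''/h$ are bounded. The function
$$\kappa=\min\{1,\,-h'/h,\,h''/h\}$$
is positive, equals $1$ near $-\infty$, and is at least $1/(2s^2\log s)$ near $+\infty$. Hence there is $u_0\ge3$ such that
\begin{equation}
\label{eq-budget}
h(s)\sqrt{\kappa(s)}\ge\frac1{2u\log u}\qquad\text{whenever }u\ge u_0\text{ and }s\le u.
\end{equation}

Let $E=\R\times\HH^3$, with coordinates $(x,w,y)$. A smooth function $\tau\colon\R\to\R$ defines a smooth metric on $E$:
$$g_\tau=h(s)^2dx^2+dr^2+\sinh^2r\,\big(d\theta+\tau(u)\,dx\big)^2+\cosh^2r\,du^2.$$
We write $\bar g$ for the metric with $\tau=0$. Given $\varepsilon>0$, we call $\tau$ \emph{$\varepsilon$-slow} if it is constant on $(-\infty,u_0]$ and
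$$|\tau'(u)|+|\tau''(u)|\le\frac{\varepsilon}{u\log u}\qquad\text{for }u\ge u_0.$$

\begin{lemma}
\label{lemma-curvature}
There are $\varepsilon,C>0$ such that, for every $\varepsilon$-slow $\tau$, the metric $g_\tau$ satisfies
\begin{equation}
\label{eq-estimates}
-C\le K\le-\kappa(s)/2,\qquad|ds|=1,\qquad|dx|=1/h(s).
\end{equation}
\end{lemma}

\begin{proof}
The metric is invariant under translations in $x$, so we work at $x=0$. In terms of the new angle $\theta+x\tau(u)$, which we call $\theta$ again, it becomes $h^2dx^2+g_x$, where
$$g_x=dr^2+\sinh^2r\,(d\theta-x\,d\tau)^2+\cosh^2r\,du^2.$$
At $x=0$ the slice is $(\HH^3,g_H)$, and the two equalities in \eqref{eq-estimates} follow.

Put $\eta=(|\tau'(u)|+|\tau''(u)|)/h(s)$. By \eqref{eq-budget}, $\eta^2\le4\varepsilon^2\kappa(s)$ everywhere. Let $J=\sinh^2r\,d\theta$. In the metric $g_H$ the tensors $J$ and $\nabla J$ are $O(\cosh r)$, while $du$ and $\nabla du$ are $O(1/\cosh r)$. Here and below the implicit constants depend only on $h$. The second fundamental form of the slice is
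$$B=\frac{\partial_xg_x}{2h}=-\frac{J\otimes d\tau+d\tau\otimes J}{2h}.$$
Therefore $B$ and $\nabla B$ are $O(\eta)$. Similarly $h^{-2}\partial_x^2g_x=2h^{-2}\sinh^2r\,d\tau^2$ is $O(\eta^2)$.

Let $\xi$ be the unit normal of the slice. By the Gauss equation, planes tangent to the slice have curvature $-1+O(\eta^2)$. By the Codazzi equation, the components of the curvature tensor with exactly one entry $\xi$ are $O(\eta)$. For a unit vector $v$ tangent to the slice,
$$K(\xi,v)=-\frac{\nabla^2h(v,v)}{h}-\frac{\partial_x^2g_x(v,v)}{2h^2}+|B(v,\cdot)|^2=-\frac{\nabla^2h(v,v)}{h}+O(\eta^2).$$
Since $\nabla^2h=h''ds^2-h'(g_H-ds^2)$, the quantity $\nabla^2h(v,v)/h$ is bounded and is at least $\kappa$. As $\eta$ is bounded, this proves the lower bound on $K$.

Every tangent plane has an orthonormal basis $v_1$, $\cos\alpha\,\xi+\sin\alpha\,v_2$, where $v_1,v_2$ are orthonormal and tangent to the slice. Its curvature is at most
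$$-\kappa\cos^2\alpha-\sin^2\alpha+O(\eta)\,|\sin\alpha\cos\alpha|+O(\eta^2)\le-\kappa\cos^2\alpha-\tfrac34\sin^2\alpha+O(\eta^2).$$
Since $\kappa\le1$ and $\eta^2\le4\varepsilon^2\kappa$, this is at most $-\kappa/2$ when $\varepsilon$ is small.
\end{proof}

We fix $\varepsilon$ and $C$ as in the lemma. Since $\int du/(u\log u)$ diverges, any amount of twisting can be undone. More precisely, given $\tau_0\in\R$ and $u_1\ge u_0$, there is an $\varepsilon$-slow function that equals $\tau_0$ on $(-\infty,u_1]$ and vanishes near $+\infty$. For $u\ge u_1$ one can take
$$\tau(u)=\tau_0\,\beta\big(\lambda(\log\log u-\log\log u_1)\big),$$
where $\beta$ is smooth, equal to $1$ near $0$ and to $0$ on $[1,\infty)$, and $\lambda>0$ is small.

\begin{proof}[Proof of Theorem \ref{theo-rationals}]
Let $A<\Q$. Denote by $T_\ell$ the translation of $E$ by $\ell$ in the coordinate $x$. If $A$ is cyclic or trivial, its action by these translations on $(E,\bar g)$ is enough. Otherwise write $A=\bigcup_{j\ge0}\ell_j\Z$ with $\ell_j=p_j\ell_{j+1}>0$ and integers $p_j\ge2$. Put
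$$D(\rho)=\{(x,w,y)\in E:|w|^2+y^2<\rho^2\}.$$

\medskip
\noindent\textbf{Step 1:} \emph{there are metrics $g^j$ on $E$, radii $\rho_j>0$ and diffeomorphisms $f_j$ of $E$ with the following properties, where $Y_j=(D(3\rho_j),g^j)$.}
\begin{itemize}
\item[(1)] \emph{$g^j$ is $T_{\ell_j}$-invariant, satisfies \eqref{eq-estimates}, and equals $\bar g$ outside $D(\rho_j)$.}
\item[(2)] \emph{$f_j$ preserves $x$ and $y$, commutes with $T_{\ell_j}$, and is a Riemannian isometry from $Y_j$ onto an open subset of $(D(\rho_{j+1}),g^{j+1})$.}
\item[(3)] \emph{$T_af_j(Y_j)\cap f_j(Y_j)=\emptyset$ for every $a\in\ell_{j+1}\Z\setminus\ell_j\Z$.}
\end{itemize}

Start with $g^0=\bar g$ and $\rho_0=1$. Given $g^j$ and $\rho_j$, put $p=p_j$ and consider the following isometries of $\bar g$:
$$b(x,w,y)=(x+\ell_{j+1},\,e^{2\pi\sqrt{-1}/p}\,w,\,y),\qquad\iota(x,w,y)=(x,\,w+w_0,\,y).$$
For large $|w_0|$ the sets $b^k\iota(D(3\rho_j))$, $0\le k<p$, have disjoint closures. Define a metric $g'$ as $(b^k\iota)_*g^j$ on the $k$-th set and as $\bar g$ elsewhere. It is smooth by (1). It is $b$-invariant, because $b^p=T_{\ell_j}$ commutes with $\iota$ and preserves $g^j$. Choose $\rho'\ge e^{u_0}$ such that $D(\rho')$ contains all these sets.

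Now put $\tau_0=2\pi/\ell_j$ and $\Theta(x,w,y)=(x,\,e^{\sqrt{-1}\,\tau_0x}\,w,\,y)$. Then $\Theta\circ T_{\ell_{j+1}}=b\circ\Theta$, so $\Theta^*g'$ is $T_{\ell_{j+1}}$-invariant. Outside $D(\rho')$ it equals $\Theta^*\bar g$, which is the metric $g_\tau$ with $\tau\equiv\tau_0$.

Choose an $\varepsilon$-slow $\tau$ and a radius $\rho_{j+1}>2\rho'$ such that $\tau(u)=\tau_0$ for $u\le\log(2\rho')$ and $\tau(u)=0$ for $u\ge\log\rho_{j+1}$. Define $g^{j+1}$ as $\Theta^*g'$ on $D(2\rho')$ and as $g_\tau$ outside $D(\rho')$. The maps $b,\iota,\Theta$ preserve $s$ and $dx$, so $g^{j+1}$ satisfies \eqref{eq-estimates} by induction and by Lemma \ref{lemma-curvature}. This gives (1). The map $f_j=\Theta^{-1}\circ\iota$ satisfies (2). Finally $T_{k\ell_{j+1}}f_j=\Theta^{-1}b^k\iota$ for every $k\in\Z$, which gives (3).

\medskip
\noindent\textbf{Step 2:} \emph{the direct limit $Y$ of the manifolds $Y_j$ along the maps $f_j$ is a Hadamard manifold with $-C\le K<0$.}

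The manifold $Y$ is an increasing union of contractible open sets, so it is simply connected. The functions $x$ and $s$ are defined on $Y$, and \eqref{eq-estimates} holds there. It remains to prove completeness.

Fix $o\in D(\rho_0)\subset Y_0$. The shells $\{\rho_i\le e^u\le2\rho_i\}\subset Y_i$ are pairwise disjoint in $Y$. On each of them the metric is $\bar g$, for which $|du|\le1$. A curve that starts at $o$ and leaves the subset $D(2\rho_j)$ of $Y_j$ crosses $j+1$ shells, so its length is at least $(j+1)\log2$. Hence every ball centred at $o$ lies in the subset $D(2\rho_j)$ of some $Y_j$. By \eqref{eq-estimates} the function $s$ is bounded on the ball, and therefore so is $x$. So the ball is relatively compact in $Y_j$.

\medskip
\noindent\textbf{Step 3:} \emph{$A$ acts freely and properly by isometries on $Y$.}

By (2) the actions of the groups $\ell_j\Z$ on the manifolds $Y_j$ are compatible. They define an isometric action of $A$ on $Y$, in which $a\in A$ increases $x$ by $a$. In particular the action is free.

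Consider a ball centred at $o$ and contained in $Y_j$. If $a\cdot o$ lies in it, then $a\in\ell_j\Z$ by (3). Moreover $|a|$ is bounded, since $x$ is bounded on the ball. There are only finitely many such $a$, so the action is proper. After rescaling, $A\backslash Y$ is the required manifold.
\end{proof}

\begin{obs}
\label{rmk-sharp}
The function $s$ is $1$-Lipschitz on $Y$. So \eqref{eq-estimates} gives $K\le-\mathrm{const}/(t^2\log t)$ at large distance $t$ from $o$. Since $\int dt/(t\log t)$ diverges, $Y$ is a visibility manifold by the criterion of Eberlein and O'Neill \cite[\S 5]{EO73}.

The dimension $4$ cannot be lowered. A discrete abelian group of isometries of a Hadamard manifold that is not finitely generated preserves a Busemann function \cite[Lemmas 2.1 and 2.2]{Bel12}. If it is torsion-free, it acts freely and properly on a horosphere. In dimension at most $3$ it would then be the fundamental group of a manifold of dimension at most $2$, and the abelian ones among these groups are finitely generated.
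\end{obs}

\section{The proofs of Theorems \ref{theo-classification} and \ref{theo-polycyclic}}

\begin{proof}[Proof of Theorem \ref{theo-classification}, \textup{(i)}$\Rightarrow$\textup{(ii)}]
By Proposition \ref{prop-solvable} we can take $\Gamma_1$, $\bG$ and $N$ as in Lemma \ref{lemma-linear}. We have to show that $N$ is finitely generated.

It is enough to prove this for the centre $Z$ of $N$. Indeed, let $Z_i$ be the upper central series of $N$, whose factors are torsion-free. By (F4) there is a finite set $S\subset N$ such that every element of $N$ has a positive power in $\langle S\rangle$. For $g\in Z_{i+1}$, the homomorphism $h\mapsto[g,h]$ from $N$ to $Z_i/Z_{i-1}$ is then determined by its values on $S$. So $Z_{i+1}/Z_i$ embeds in $(Z_i/Z_{i-1})^S$, and finite generation passes from $Z=Z_1$ to $N$.

Suppose that $Z$ is not finitely generated. The logarithm identifies $Z\otimes\Q$ with a subspace of the Lie algebra of $\bG$, on which $\Gamma_1$ acts by the adjoint representation. This action has abelian image, since $[\Gamma_1,\Gamma_1]\subset N$. Among the $\Gamma_1$-invariant subspaces $W\subset Z\otimes\Q$ for which $M=W\cap Z$ is not finitely generated, choose one of least dimension.

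Let $t\in\Gamma_1$ act on $W$ as $T$. By Theorem \ref{theo-finiteness}(a), some eigenvalue of $T$ is a root of unity. So $L=T^j-\id$ is not invertible for some $j\ge1$. The kernel and the image of $L$ are $\Gamma_1$-invariant. If $L\ne0$, both are proper subspaces of $W$. Then $M\cap\ker L$ and $L(M)$ are finitely generated by minimality, and so is $M$, a contradiction. Hence $T^j=\id$.

The image of $\Gamma_1$ in $\GL(W)$ is therefore periodic, hence finite. The kernel of the action on $W$ has finite index, so it is Zariski dense in the connected group $\bG$. Thus the action is trivial, and $M$ is central in $\Gamma_1$. Every element of $M\subset N$ has a positive power in $[\Gamma_1,\Gamma_1]$. By Theorem \ref{theo-finiteness}(b) the group $M$ is finitely generated, against its choice.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo-classification}, \textup{(ii)}$\Rightarrow$\textup{(i)}]
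Call $\Gamma'$ and $N'$ the subgroups provided by (ii). Lemma \ref{lemma-linear} applies to $\Gamma'$ and gives $N\triangleleft\Gamma_1<\GL_d(\Q)$ with $\Gamma_1/N<\Q^r$. The elements of $N$ have powers in $[\Gamma',\Gamma']$, and $\Gamma'/N'$ is torsion-free abelian. So $N\subset N'$, and $N$ is finitely generated. A finitely generated unipotent group of rational matrices has bounded denominators. Hence $N$ acts properly on the nonpositively curved symmetric space $P=\GL_d(\R)/O(d)$.

Let $Y$ be the Hadamard $4$-manifold with a proper action of $\Q$ given by Theorem \ref{theo-rationals}. Let $\Gamma_1$ act on $X_1=P\times Y^r$, through $\GL_d(\Q)$ on the first factor and through $\Q^r$ on the second. The elements that move a given point of $X_1$ by a bounded amount have finite image in $\Q^r$, and only finitely many of them lie in each coset of $N$. So the action is proper. It is free because $\Gamma_1$ is torsion-free.

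Replace $\Gamma_1$ by its normal core in $\Gamma$. The induced action of $\Gamma$ on the product of $[\Gamma:\Gamma_1]$ copies of $X_1$ is proper, and $\Gamma_1$ acts freely. To make it faithful, we add a Euclidean factor carrying the regular representation of $\Gamma/\Gamma_1$. The result is a Hadamard manifold of bounded curvature, which we rescale.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo-polycyclic}]
If a finitely generated group satisfies condition (ii) of Theorem \ref{theo-classification}, then $A$ is finitely generated, so $\Gamma_1$ is polycyclic. Conversely, all subgroups of a virtually polycyclic group are finitely generated, so such a group satisfies (ii) by Lemma \ref{lemma-linear}.
\end{proof}

\end{document}
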